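\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{main-theorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Ext}{{\textstyle\bigwedge}}

\begin{document}

\title[GIT stability of syzygies in large genus]{GIT stability of syzygies of smooth canonical curves of large genus}
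\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $p^{th}$ syzygy point of a smooth canonical curve of large genus $g$ is GIT stable for all $p$ up to a constant multiple of $\sqrt g$, unless the curve is a double cover of a curve of genus at most about $g/5$ or a triple cover of a curve of genus at most about $g/30$. Examples show that the constants $1/5$ and $1/30$, and the order of magnitude $\sqrt g$, cannot be improved.
\end{abstract}

\maketitle

\section{Introduction}

The $p^{th}$ syzygy point of a canonical curve is the point of a Grassmannian that records the linear syzygies of order $p$ among the quadrics containing the curve. These points were introduced by Deopurkar, Fedorchuk, and Swinarski \cite{DFS}, following Keel's proposal to reach the last stages of the log minimal model program for $\overline M_g$ through their GIT quotients. To compare such a quotient with $\overline M_g$, one needs to know which smooth curves it parameterizes. This is the question we address.

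The main theorem of \cite{DFS} says that the $1^{st}$ syzygy point of a general curve of odd genus is semi-stable. It is proved by specializing to a ribbon, so it gives no information about any particular smooth curve. Fedorchuk \cite{F} later treated all syzygy points of a general K3 surface of odd genus, studied curves of genus six, and conjectured that all syzygy points of a general canonical curve are semi-stable. The $0^{th}$ syzygy point is the $2^{nd}$ Hilbert point. It is semi-stable for a general curve by Alper, Fedorchuk, and Smyth \cite{AFS}, and for every Gieseker--Petri general curve by Fedorchuk and Jensen \cite{FJ}. The latter authors also show that it is unstable for bielliptic curves of genus at least $7$ and for trigonal curves with positive Maroni invariant.

We show that in large genus the only curves whose syzygy points of low order can fail to be stable are double and triple covers. No generality or parity assumption is needed.

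\begin{main-theorem}[Theorem \ref{T:main}]
For every $\varepsilon>0$ there exist $\gamma>0$ and $g_0$ with the following property. Let $C$ be a smooth curve of genus $g\geq g_0$ which is neither a double cover of a curve of genus $\leq(\frac15+\varepsilon)g$ nor a triple cover of a curve of genus $\leq(\frac1{30}+\varepsilon)g$. Then the $p^{th}$ syzygy point of $C$ is stable for all $0\leq p\leq\gamma\sqrt g$.
\end{main-theorem}

The excluded curves depend on at most $2g+1$ moduli. Thus the theorem applies outside a locus of codimension $g-4$ in $M_g$, and in particular to a general $k$-gonal curve for every $k\geq4$. Neither $\frac15$ nor $\frac1{30}$ can be lowered, already for $p=1$, and the statement is false for $p=\lceil7\sqrt g\,\rceil$; see Theorem \ref{T:sharp}.

In \cite{DFS} the syzygy point is defined for curves with property $(N_p)$. The definition makes sense for all curves, and we do not assume $(N_p)$, so Green's conjecture plays no role here. Our examples with $p=\lceil7\sqrt g\,\rceil$ do not satisfy $(N_p)$, and we do not know whether the theorem extends to larger $p$ for curves that do. We also do not compute $g_0$, and we do not decide stability for each of the excluded curves.

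We verify the Hilbert--Mumford criterion on the curve itself, without degenerating it. Given a weighted filtration of $\HH^0(K_C)$, we find a subspace, of dimension polynomial in $\log g$, whose Koszul complex accounts for almost all cosyzygies and does so with small weight. The geometric inputs are versions of the theorems of Noether and Petri for arbitrary subspaces of small codimension in $\HH^0(K_C)$.

Several tools are borrowed. Divisors supporting a class in $\HH^1(T_C)$ are studied in \cite{CP,BGN,GST}. Castelnuovo-type bounds for products were applied to filtrations of $\HH^0(K_C)$ by Lu and Zuo \cite{LZ}; for their relation to Freiman's theorem see \cite{CZ}. The use of kernel bundles filtered by general points follows Green and Lazarsfeld \cite{GL}, and Lemma \ref{L:few} rests on an observation of Flanders \cite{Fl}. The constant $\frac15$ is the one suggested by the slopes of the double cover fibrations in \cite{CS}.

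\subsection*{Outline of the paper}
Section \ref{S:syzygies} contains the definitions and the precise statements. Section \ref{S:products} collects estimates for products of linear series. In Section \ref{S:stability} we deduce the main theorem from the existence of three sets of monomials, which are constructed in Section \ref{S:construction}. The unstable examples are in Section \ref{S:examples}.

\section{Syzygies of canonical curves}\label{S:syzygies}

Let $C$ be a smooth projective non-hyperelliptic curve of genus $g$ over $\CC$, with canonical class $K$. We write $V=\HH^0(K)$ and $R_m=\HH^0(mK)$.

\subsection{Koszul cohomology}
Let $d\colon\Ext^{j+1}V\otimes R_q\to\Ext^jV\otimes R_{q+1}$ be the Koszul differential, and $K_{j,q}(C)$ its homology at $\Ext^jV\otimes R_q$. For a subspace $A\subset V$, set
\[
B_j(A)=d\bigl(\Ext^{j+1}A\otimes V\bigr)\subset\Ext^jA\otimes R_2 .
\]
With $\Gamma_p=(\Ext^{p+1}V\otimes V)/\Ext^{p+2}V$, we have an exact sequence
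\[
0\to K_{p+1,1}(C)\to\Gamma_p\to B_p(V)\to0 .
\]
For $m\geq2$, define integers $z_j(m)$ by
\[
\sum_jz_j(m)x^j=(g-1)(3+x)(1+x)^{m-2}.
\]
Then $z_0(m)=3g-3$, $z_1(m)=(3m-5)(g-1)$, $0\leq z_j(m)\leq4gm^j$, and
\begin{equation}\label{E:vandermonde}
z_q(m)=\sum_jz_j(m')\binom{m-m'}{q-j}\qquad(2\leq m'\leq m).
\end{equation}
We have $K_{j,q}(C)=0$ for $q\geq3$ and $j\leq g-3$ \cite{G}. Hence, for $p\leq g-2$, the kernel of $d$ on $\Ext^pV\otimes R_2$ has dimension $\sum_i(-1)^i\binom g{p-i}(2i+3)(g-1)=z_p(g)$. In particular,
\begin{equation}\label{E:upper}
\dim B_p(V)\leq z_p(g),
\end{equation}
with equality exactly when $K_{p,2}(C)=0$.

\subsection{Syzygy points}

\begin{definition}
The \emph{$p^{th}$ syzygy point} of $C$ is the quotient $\Gamma_p\to B_p(V)$, regarded as a point of the Grassmannian of quotients of $\Gamma_p$ of that dimension. Stability refers to the action of $\SL(V)$ and the Pl\"ucker linearization.
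\end{definition}

If $C$ satisfies $(N_p)$, then $K_{p,2}(C)=0$ and this is the point defined in \cite{DFS}. For $\varepsilon>0$, consider the condition
\begin{equation}\tag{$*$}\label{E:star}
\parbox{0.82\textwidth}{$C$ has no map of degree $2$ onto a curve of genus $\leq(\frac15+\varepsilon)g$, and no map of degree $3$ onto a curve of genus $\leq(\frac1{30}+\varepsilon)g$.}
\end{equation}

\begin{theorem}\label{T:main}
For every $\varepsilon>0$ there exist $\gamma>0$ and $g_0$ such that, if $C$ has genus $g\geq g_0$ and satisfies \eqref{E:star}, then its $p^{th}$ syzygy point is stable for all $0\leq p\leq\gamma\sqrt g$.
\end{theorem}

\begin{theorem}\label{T:sharp}
For $g$ sufficiently large, the $p^{th}$ syzygy point of $C$ is not semi-stable in the following cases.
\begin{enumerate}
\item $C$ satisfies $(N_p)$, $1\leq p\leq\sqrt g$, and $C$ is a double cover of a curve of genus $h<g/5$, or a simple cyclic triple cover of a curve of genus $h\leq g/30$.
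\item $C$ is a simple cyclic quadruple cover of an elliptic curve, and $p=\lceil7\sqrt g\,\rceil$.
\end{enumerate}
The covers in \textup{(1)} satisfy $(N_1)$ whenever $h\geq1$. The curves in \textup{(2)} satisfy \eqref{E:star} with $\varepsilon=\frac1{10}$.
\end{theorem}

Here a \emph{simple cyclic cover} of degree $e$ is obtained by extracting an $e^{th}$ root of a section of $L^{\otimes e}$ with simple zeros, where $L$ is a line bundle of positive degree.

\subsection{Weights and monomials}
A \emph{filtration} of a finite-dimensional vector space $X$ is an increasing, right-continuous family of subspaces $X_t$, with $X_t=0$ for $t<0$ and $X_t=X$ for $t\gg0$. The \emph{weight} of a non-zero vector is the least $t$ for which it lies in $X_t$. A basis is \emph{adapted} if each $X_t$ is spanned by a part of it. An adapted basis can be chosen compatibly with any given flag of subspaces. The sum of its weights is
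\[
w(X)=\int_0^\infty\codim X_t\,dt .
\]
Subspaces, quotients, and tensor products inherit filtrations. A filtration of $V$ is \emph{normalized} if $0\neq V_0\neq V$. It induces a filtration of $\Gamma_p$, and so of the quotient $B_p(V)$. Shifting the weights of a one-parameter subgroup so that the smallest one is $0$, we see from the Hilbert--Mumford criterion that the $p^{th}$ syzygy point is stable if
\begin{equation}\label{E:HM}
w\bigl(B_p(V)\bigr)<\frac{p+2}{g}\,\dim B_p(V)\cdot w(V)
\end{equation}
for all normalized filtrations. It is not semi-stable if the opposite strict inequality holds for some filtration with integer weights.

Fix a basis $x_1,\dots,x_g$ of $V$, and let $A$ be spanned by a part of it. A \emph{monomial of order $j$ in $A$} is a non-zero tensor $(x_{i_0}\wedge\dots\wedge x_{i_j})\otimes x_k$ whose wedge factors $x_{i_0},\dots,x_{i_j}$ lie in $A$. The last factor $x_k$ is unrestricted. A set $\cC$ of monomials is \emph{independent} if their images under $d$ are linearly independent. If the basis is adapted, $w(\cC)$ denotes the sum of the weights of all factors of all members of $\cC$. Then $w(B_p(V))$ is the minimum of $w(\cC)$ over the maximal independent sets of order $p$ in $V$.

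\begin{lemma}[Extension]\label{L:extension}
Let $A'\subset A$ be spanned by parts of the basis, and for each $j$ let $\cC_j$ be an independent set of order $j$ in $A'$. Consider the monomials $x_I\wedge\mu$, where $\mu\in\cC_j$ for some $j$, and $x_I$ is a product of $q-j$ basis vectors of $A$ not in $A'$. They form an independent set of order $q$ in $A$.
\end{lemma}

\begin{proof}
We have $d(x_I\wedge\mu)=\pm x_I\wedge d\mu$ modulo terms with $j+1$ wedge factors in $A'$. In a linear relation, consider the smallest $j$ that occurs.
\end{proof}

\section{Products of linear series}\label{S:products}

In Sections \ref{S:products}--\ref{S:construction}, the curve $C$ satisfies \eqref{E:star} and $g$ is large in terms of $\varepsilon$. We may and do assume $\varepsilon\leq1/4000$. Implied constants depend only on $\varepsilon$, the symbol $o(\cdot)$ refers to $g\to\infty$, and $\tO(x)$ means $O(x(\log g)^{O(1)})$. We write $XX'$ for the span of the products of elements of $X$ and $X'$, and $c(W)$ for the codimension of a subspace $W\subset V$. A space of sections or of rational functions on a curve is \emph{birational} if the ratios of its elements generate the function field.

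\begin{lemma}\label{L:product}
Let $Y$ be a smooth curve of genus $h$ with function field $F$. Let $X\subset F$ and $X'$ be complex vector spaces of dimensions $a,b\geq1$.
\begin{enumerate}
\item If $X'$ lies in an $F$-vector space and its $F$-span has dimension $k$, then $\dim XX'\geq b+k(a-1)$.
\item If $X'\subset F$ and $X$ is birational, then $\dim XX'\geq a+b+\min(a,b,h)-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=1$, part (1) follows by counting orders of vanishing at a point. In general, apply this to the graded pieces of a complete flag of $F$-subspaces spanned by elements of $X'$.

For (2), we may assume $b\geq2$ and $1\in X'$. If $X'$ is not birational, then $X$ spans a space of dimension at least $2$ over the field generated by $X'$, and (1) gives $\dim XX'\geq a+2b-2$. Otherwise regard $X$ and $X'$ as base point free series. By symmetry, assume $\deg X\geq\deg X'$. Let $\Theta$ be the divisor of a general $x\in X$. The restrictions of $X$ and $X'$ to $\Theta$ have dimensions at least $a-1$ and $b-1$. By the uniform position theorem \cite[Ch.~III]{ACGH}, that of $XX'$ has dimension at least $\min(\deg X,a+b-3)$. The kernel of the restriction contains $xX'$. Finally, $\deg X\geq\min(2a-2,a+h-1)$ by the theorems of Clifford and Riemann--Roch.
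\end{proof}

For an effective divisor $D$ on $C$, put $\ell(D)=g-h^0(K-D)$. Clifford's theorem gives $\deg D\leq2\ell(D)$ when $\ell(D)<g$.

\begin{lemma}\label{L:covers}
\begin{enumerate}
\item Suppose that the ratios of elements of $W\subset V$ lie in a subfield of $\CC(C)$ of index $e\geq2$. Then $\dim W\leq(\frac45-\varepsilon)g$. If $e=3$, then $\dim W\leq\frac{19}{30}g$. In particular, every subspace with $c(W)\leq g/5$ is birational.
\item If $\ell(D)\leq g/200$, then $\ell(D)\geq\frac34\deg D$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the moving part of $W$ is pulled back from a series of degree at most $(2g-2)/e$ on a curve of some genus $h\leq(g-1)/e+1$. So $\dim W\leq\max\bigl(h,\frac{2g-2}e-h+1\bigr)$, and we apply \eqref{E:star}.

In (2), suppose $r=\dim|D|>\frac14\deg D$. Then $|D|$ maps $C$ with degree at most $3$ onto a curve in $\PP^r$ of degree $d'<4r$ and geometric genus $h$. If $r=1$, then $h=0$. Otherwise Castelnuovo's bound gives
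\[
h\leq\frac{(d'-1)^2}{2(r-1)}\leq3\deg D\leq6\ell(D)<\frac g{30}.
\]
So the map is not birational, and its existence contradicts \eqref{E:star}.
\end{proof}

The next result is a quantitative form of Noether's theorem.

\begin{prop}\label{P:noether}
Let $W,U\subset V$ satisfy $c:=c(W)+c(U)\leq g/1000$. Then $WU$ has codimension at most $\frac43c$ in $R_2$.
\end{prop}

\begin{proof}
Let $\Xi\subset R_2^\vee$ be the annihilator of $WU$. Say that $\xi\in R_2^\vee$ is \emph{supported} on an effective divisor $Z$ if it vanishes on $\HH^0(2K-Z)$. We first show that each $\xi\in\Xi$ is supported on a divisor of degree at most $4c$.

The class $\xi$ defines an extension $0\to\cO\to\cE\to K\to0$. The sections of $K$ that lift to $\cE$ form the kernel $N$ of the bilinear form $\xi(xy)$ on $V$. Since $W$ and $U$ are orthogonal, $c(N)\leq c$, so $N$ is birational. The sequence $0\to\cE\to\Sym^2\cE\to K^{\otimes2}\to0$ and Lemma \ref{L:product} give
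\[
h^0(\Sym^2\cE)\geq h^0(\cE)+\dim N^2\geq4(g-c)-2 .
\]
On the other hand, $\Sym^2\cE=K\otimes\ad\cE$ has $3g-3+h^0(\ad\cE)$ sections. Hence $h^0(\ad\cE)\geq g+1-4c>3$, and $\cE$ is not semi-stable. Its destabilizing line subbundle maps non-trivially to $K$, so it is $K-Z$ with $Z$ effective and $\deg Z<g-1$. The extension splits over $K-Z$, which means that $\xi$ is supported on $Z$. The bundle $\ad\cE$ has a filtration with quotients $K-2Z$, $\cO$, and $2Z-K$. Therefore $\ell(2Z)\leq4c$, and $\deg Z\leq4c$ by Clifford's theorem.

Divisors of degree at most $2g-3$ impose independent conditions on $R_2$. So each $\xi\in\Xi$ has a smallest support $Z_\xi$ among the divisors of degree at most $g-2$, and the smallest support of a general combination of $\xi$ and $\xi'$ is $\max(Z_\xi,Z_{\xi'})$. Choose $\xi$ for which $Z=Z_\xi$ has maximal degree. Then all of $\Xi$ is supported on $Z$. If $D_W$ and $D_U$ are the base divisors, then $\Xi$ contains every functional supported on $D_W+D_U$. Hence $Z=D_W+D_U+Z'$ with $Z'\geq0$. Put $d_0=\deg(D_W+D_U)$ and $z=\deg Z'$.

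Let $s$ be the sum of the dimensions of the images of $W$ in $\HH^0((K-D_W)|_{Z'})$ and of $U$ in $\HH^0((K-D_U)|_{Z'})$. By minimality of $Z$, the functional $\xi$ pairs these two $z$-dimensional spaces perfectly. The images are orthogonal, so $s\leq z$. By Lemma \ref{L:covers}(2),
\[
s\geq\ell(D_W+Z')+\ell(D_U+Z')-c\geq\tfrac34(d_0+2z)-c .
\]
A general element of either image is a generator along $Z'$. So the image of $WU$ in $\HH^0(2K|_Z)$ has dimension at least $s/2$, and
\[
\dim\Xi\leq d_0+z-\tfrac12s\leq d_0+2z-\tfrac43s\leq\tfrac43c .\qedhere
\]
\end{proof}

\subsection{Kernel bundles}\label{S:kernel}
For $A\subset V$ with base divisor $D_A$, let $M_A$ be the kernel of $A\otimes\cO\to\cO(K-D_A)$. If $A'\subset A$ is a hyperplane, there is an exact sequence
\begin{equation}\label{E:kernel}
0\to M_{A'}\to M_A\to\cO(D_A-D_{A'})\to0 .
\end{equation}
We put $\kappa(A)=h^1(\Ext^2M_A\otimes K)$.

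Fix $W\subset V$ with $c=c(W)\leq g/5$. Its base divisor $D$ has degree at most $2c$. Let $S$ be a general set of $\dim W-2$ points of $C$; we identify its subsets with divisors. Since $W$ is birational, the pencil $P=W(-S)$ has base divisor exactly $D+S$. For $P\subset A\subset W$, we thus have $D_A=D+S_A$ with $S_A\subset S$. For $E\subset S_A$, define
\[
\df(A,E)=h^0(2K-D_A-E)-\dim\bigl(A\cdot\HH^0(K-E)\bigr).
\]

\begin{lemma}\label{L:defect}
Let $P\subset A'\subset A\subset W$.
\begin{enumerate}
\item For $E\subset S_A$, we have $h^1(M_A\otimes K(-E))=\dim A+\df(A,E)$.
\item For $E\subset S$, we have $|E|\leq\df(P,E)\leq|E|+c$.
\item For $E\subset S_A$, we have $\df(A,E)\leq\df(A',E)$.
\item If $\dim A/A'=1$, then $\kappa(A)\leq\kappa(A')+\dim A'+\df(A',S_{A'}\setminus S_A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $h^1(K-E)=1$ for every $E\subset S$, and $h^1(2K-D_A-E)=0$ because $\deg(D+2S)<2g-2$. This gives (1). For (2), use $M_P=\cO(D+S-K)$ and Serre duality to get $\df(P,E)=h^0(K-D)-\dim W+|E|$. Part (3) follows from (1) and \eqref{E:kernel}, adding one vector at a time. Part (4) follows from the second exterior power of \eqref{E:kernel}.
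\end{proof}

\begin{lemma}\label{L:few}
Let $W,U\subset V$ be non-zero, and let $A$ be spanned by $k\geq4$ general elements of $W$. Then there is a subspace $U'\subset U$ with
\[
WU'\subset AU\qquad\text{and}\qquad\dim U/U'\leq\frac{15\,(c(W)+c(U))}{k-3}.
\]
\end{lemma}

\begin{proof}
Let $A_j$ be the span of the first $j$ elements $a_1,\dots,a_j$. We claim that $A_3U$ has codimension at most $15(c(W)+c(U))$ in $R_2$. This is trivial if $c(W)\geq g/5$. Otherwise, for general $y\in W$, Lemma \ref{L:defect} shows that $(P+\CC y)V$ has codimension at most $\deg D+c(W)\leq3c(W)$. The same holds for $A_3V$ by semicontinuity, and replacing $V$ by $U$ loses at most $3c(U)$ dimensions.

Hence, for some $4\leq j\leq k$, the rank of $a_j\colon U\to R_2/A_{j-1}U$ is at most the stated bound. Let $U'$ be its kernel. As $a_j$ is general, this rank is maximal among all elements of $W$. If some $a\in W$ mapped a vector of $U'$ outside the image of $a_j$, then $a_j+ta$ would have larger rank for general $t$. So $WU'\subset A_jU$.
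\end{proof}

\section{Stability of the $p^{th}$ syzygy point}\label{S:stability}

The following proposition is proved in Section \ref{S:construction}. Its statement does not involve $p$.

\begin{prop}\label{P:sets}
There is $\delta>0$, depending only on $\varepsilon$, with the following property. Let $V$ carry a normalized filtration, and put $\sigma=w(V)$. Then there exist an adapted basis, a subspace $A$ spanned by $m$ basis vectors with $3\leq m=\tO(1)$, and independent sets $\cC_j$ of order $j$ in $A$, for $j=0,1,2$, such that $|\cC_j|\leq z_j(m)$ and
\begin{align*}
|\cC_0|&=z_0(m), & w(\cC_0)&\leq(6-\delta)\sigma,\\
|\cC_1|&\geq z_1(m)-\tO(g^{1/3}), & w(\cC_1)&\leq(3g-3)\,w(A)+\tO(g^{1/3})\sigma,\\
|\cC_2|&\geq z_2(m)-O(g), & w(\cC_2)&\leq(3g-3)\,m\,w(A)+\tO(g^{1/3})\sigma .
\end{align*}
\end{prop}

Put $\beta=\binom gp$, $\rho=z_p(g)$, and $\rho'=z_{p-1}(g-1)$. From the definition,
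\[
\rho=(3g-2p-3)\binom{g-1}p,\qquad(g-2)\rho'=p\rho-(g-1)\binom{g-2}{p-1}.
\]
Hence, uniformly for $p\leq8\sqrt g$,
\begin{equation}\label{E:target}
\frac{(p+2)\rho}g=\rho'+(6+o(1))\beta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $p\leq\gamma\sqrt g$, where $\gamma\leq1$ is to be chosen, and fix a normalized filtration. Put $\beta_j=\binom{g-m}{p-j}$, so that $\beta_j\leq(2\gamma/\sqrt g)^j\beta$. Apply Lemma \ref{L:extension} to $A\subset V$ and to the sets of Proposition \ref{P:sets}. We get an independent set $\cC$ of order $p$ with $\sum_{j\leq2}|\cC_j|\beta_j$ elements. By \eqref{E:vandermonde},
\begin{equation}\label{E:missing}
\rho-|\cC|\leq\tO(g^{1/3})\beta_1+O(g)\beta_2+\sum_{j\geq3}4gm^j\beta_j\leq\bigl(O(\gamma^2)+o(1)\bigr)\beta .
\end{equation}

A basis vector outside $A$ occurs in the factors $x_I$ of members of $\cC$ at most
\[
\sum_jz_j(m)\binom{g-1-m}{p-1-j}=\rho'
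\]
times. So these factors contribute at most $\rho'(\sigma-w(A))$ to $w(\cC)$. The other factors contribute $\sum_j\beta_jw(\cC_j)$. Since we also have $\rho'=\sum_jz_j(m-1)\beta_{j+1}$, the coefficient of $w(A)$ in our bound for this sum is
\[
(3g-3)\beta_1+(3g-3)m\beta_2\leq\rho'+8g\beta_2 .
\]
It follows that
\begin{equation}\label{E:weightC}
w(\cC)\leq\Bigl(\rho'+\bigl(6-\delta+O(\gamma^2)+o(1)\bigr)\beta\Bigr)\sigma .
\end{equation}

Now complete $\cC$ to a maximal independent set. Every monomial has weight at most $2\sigma$, because its wedge factors are distinct. By \eqref{E:upper} and \eqref{E:missing}, a bound of the form \eqref{E:weightC} therefore holds for $w(B_p(V))$. On the other hand, \eqref{E:target} and \eqref{E:missing} give
\[
\frac{p+2}g\dim B_p(V)\geq\frac{p+2}g|\cC|=\rho'+(6+o(1))\beta .
\]
If $\gamma$ is small enough and $g$ is large enough, in terms of $\varepsilon$ only, then \eqref{E:HM} holds.
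\end{proof}

\section{Construction of independent sets of monomials}\label{S:construction}

\subsubsection*{Outline of the construction}
In \S\ref{S:quadratic} we bound the weight of $R_2=B_0(V)$, with a margin that does not shrink as $g$ grows. In \S\ref{S:first} we show that a small subspace of $V$ nearly achieves this bound, which gives $\cC_0$. In \S\ref{S:petri} we prove that $B_1(A)$ and $B_2(A)$ have almost the expected dimension for small general subspaces $A$. The sets $\cC_1$ and $\cC_2$ are built in \S\ref{S:second}.

\subsection{The weight of the quadratic differentials}\label{S:quadratic}

\begin{prop}\label{P:quadratic}
There is $\delta_0>0$, depending only on $\varepsilon$, such that $w(R_2)\leq(6-\delta_0)\,w(V)$ for every normalized filtration of $V$.
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of curves satisfying \eqref{E:star}, with $g\to\infty$, and of normalized filtrations with $w(R_2)\geq(6-o(1))\sigma$, where $\sigma=w(V)$. We pass to subsequences without comment.

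\textbf{Step 1} (Set-up).
Let $R_{2,u}=\sum_{s+t\leq u}V_sV_t$, $f(u)=\dim R_{2,u}$, and $n(t)=\dim V_t$. By Proposition \ref{P:noether}, we have $\codim R_{2,2t}\leq\frac83c(V_t)$ whenever $c(V_t)\leq\varepsilon g$. The least $t$ with $c(V_t)\leq\varepsilon g$ is positive, since otherwise $w(R_2)\leq\frac{16}3\sigma$. Rescale the weights so that it equals $1$. Define
\[
\Delta(T)=\int_0^{2T}f(u)\,du-6\int_0^Tn(t)\,dt .
\]
Splitting the integral for $w(R_2)$ at $2T$, we get
\begin{equation}\label{E:gain}
w(R_2)\leq6\sigma-\Delta(T)-\frac23\int_T^\infty c(V_t)\,dt\qquad(T\geq1).
\end{equation}
Let $t_1\leq1$ be the least $t$ for which $V_t$ is birational. By Lemma \ref{L:product}(2),
\begin{equation}\label{E:offdiag}
f(s+t)\geq2n(s)+n(t)-3\qquad(0\leq s\leq t,\ t\geq t_1).
\end{equation}
Taking $s=t$ shows that $\Delta$ is non-decreasing on $[t_1,2]$ up to an error $O(1)$.

\textbf{Step 2} (Consequences of a lower bound for $\Delta$).
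We claim that if $\tau\in[t_1,1]$ and $\Delta(\tau)\geq-O(1)$, then
\begin{equation}\label{E:claim}
\Delta(1)\leq o(g),\qquad\tau=1-o(1),\qquad\int_0^\tau n(t)\,dt\geq\frac g7 .
\end{equation}
Let $J=\int_1^\infty c(V_t)\,dt$, so that $\sigma\leq g+J$. Since $\Delta(1)\geq-O(1)$, inequality \eqref{E:gain} gives $J=o(g)$. It then gives $\Delta(T)\leq o(g)$ uniformly for $T\geq1$. Fix $T=1+\sqrt{J/g}$. Then $T=1+o(1)$ and $c(V_T)=o(g)$.

Suppose that $\tau\leq1-L$ for a fixed $L>0$. Put $I(y)=\int_0^y\bigl(n(T)-n(T-x)\bigr)dx$. For $0<y\leq L$, integrate \eqref{E:offdiag} along the two segments joining $(T-y,T-y)$ to $(T-y,T)$ and then to $(T,T)$. For almost all $y$ this gives
\[
o(g)\geq\Delta(T)-\Delta(T-y)\geq3I(y)-2yI'(y)-O(1).
\]
Thus $(y^{-3/2}I)'\geq-o(g)\,y^{-5/2}$. For fixed $y$ we obtain
\[
y^{-3/2}I(y)\leq L^{-3/2}I(L)+o(g)\leq gL^{-1/2}+o(g).
\]
But $n(t)<(1-\varepsilon)g$ for $t<1$, so $I(y)\geq\varepsilon gy-o(g)$. This is a contradiction for $y<\varepsilon^2L$. Hence $\tau=1-o(1)$. Finally, $V_0\neq0$ gives $f(u)\geq n(1)\geq(1-\varepsilon)g$ for $u\geq1$. So $\Delta(1)\geq(1-\varepsilon)g-6\int_0^1n$, and the last part of \eqref{E:claim} follows.

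Divide all sections by a fixed non-zero element of $V_0$, so that $V$ and $R_2=V^2$ lie in $\CC(C)$ and $1\in V_0$. If $n(t)\leq1$ for all $t<t_1$, then $\tau=t_1$ satisfies the hypothesis of \eqref{E:claim} but not its conclusion. So the spaces $V_t$ with $t<t_1$ generate a subfield $F=\CC(Y)$ of finite index $e\geq2$. Let $h$ be the genus of $Y$. Choose $\theta\in V_{t_1}\setminus F$ and set $H=F+F\theta$.

\textbf{Step 3} (Products along a path).
For $F$-subspaces $\Lambda\subset\Lambda'$ of $\CC(C)$, call
\[
\int_0^{2T}\dim\frac{R_{2,u}\cap\Lambda'}{R_{2,u}\cap\Lambda}\,du
\]
the \emph{contribution} of $\Lambda'/\Lambda$. The contributions of the graded pieces of a flag add up to $\int_0^{2T}f$. Consider the filtered spaces
\[
X_0=V\cap F,\qquad X_1=(V\cap H)/X_0,\qquad X_2=V/(V\cap H).
\]
Multiplication sends $X_0X_0$ to $F$, $X_0X_1$ to $H/F$, and both $X_1X_1$ and $X_0X_2$ to $\CC(C)/H$. We identify $X_1$ with a subspace of $F$ by means of $\theta$. If $e=3$, we do the same with $X_2$ by means of $\theta^2$.

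Fix $\tau\leq1$ and adapted bases of the $X_i$, ordered by increasing weight. A \emph{path} consists of continuous non-decreasing functions $x_i(s)$ on an interval $[0,s_1]$, with $x_i(0)=0$, such that the first $\lceil x_i(s_1)\rceil$ basis vectors of $X_i$ have weight at most $\tau$. Each $x_i$ will be either positive for $s>0$ or identically zero. Let $X_i(s)$ be the span of the first $\lceil x_i(s)\rceil$ basis vectors. Let $\nu_i$ be the positive measure on $(0,s_1]$ for which $\tau-\nu_i([s,s_1])$ is the weight of the last of these vectors; put $\nu_i=0$ if $x_i=0$. Summation by parts gives
\begin{equation}\label{E:volume}
\sum(\tau-\text{weight})=\int x_i\,d\nu_i+O(1),
\end{equation}
where the sum is over the basis of $X_i(s_1)$. The space $X_i(s)X_j(s)$ lies in the step $u=2\tau-(\nu_i+\nu_j)([s,s_1])$ of the product filtration of $X_iX_j$. Write $d_{ij}(s)=\dim X_i(s)X_j(s)$ and $f_{ij}(u)=\dim(X_iX_j)_u$. Then for every non-decreasing $\phi\geq0$,
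\begin{equation}\label{E:path}
\int_0^{2\tau}\phi(f_{ij}(u))\,du\geq\int\phi(d_{ij})\,d(\nu_i+\nu_j).
\end{equation}

\textbf{Step 4} (The case $e\geq4$).
The square of $V\cap H$ lies in $F+F\theta+F\theta^2$. So its elements satisfy a linear condition at any four points of a general fiber of $C\to Y$. Using $\lfloor(2g-3)/4\rfloor$ fibers, we see that this square has codimension at least $g/2-2$ in $R_2$. By Proposition \ref{P:noether}, $c(V\cap H)>2\varepsilon g$. Let $q(T)$ be the dimension of the image of $V_T$ in $\CC(C)/H$. Then $q(1)\geq\varepsilon g$. Let $t_2\in[t_1,1]$ be the least $t$ with $V_t\not\subset H$.

Put $v_i(t)=\int_0^t\dim(X_i)_s\,ds$. Let $\tau$ be the first $t>0$ at which either $t=t_2$ or $v_1(t)=v_0(t)$, and write $v=v_0(\tau)$ and $v'=v_1(\tau)$. Then $\tau\geq t_1$, $v'\leq v$, and $\int_0^\tau n=v+v'$. In the rest of this step we suppress errors $O(1)$.

By Lemma \ref{L:product}(1), the contribution of $F$ is at least $4v$. Let $a=\dim(X_0)_\tau$ and $b=\dim(X_1)_\tau$. The path $(x_0,x_1)=(as,bs)$, $0\leq s\leq1$, shows that the contribution of $H/F$ is at least $(1+\frac ba)v+(1+\frac ab)v'\geq v+v'+2\sqrt{vv'}$. Hence, if $Q(T)$ denotes the contribution of $\CC(C)/H$,
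\begin{equation}\label{E:four}
\Delta(T)\geq Q(T)+2\sqrt{vv'}-v-5v'-6g(T-\tau)\qquad(\tau\leq T\leq1).
\end{equation}
We claim that $Q(\tau)\geq4v'$, and that for $t_2\leq T\leq1$,
\begin{equation}\label{E:Q}
Q(T)\geq5v',\qquad Q(T)\geq v+v'+\tau q(T).
\end{equation}

Suppose first that $v'>0$. Then $t_1<t_2$, so $\theta$ generates $\CC(C)$ over $F$. Let $H'=H+F\theta^2$. The product $X_1X_1$ contributes $4v'$ to $H'/H$. Take $y\in V_T\setminus H$. If $y\notin H'$, the spaces $y(V_t\cap F)$ with $t\leq\tau$ contribute $v\geq v'$ to $\CC(C)/H'$. If $y\in H'$, then $\theta y\notin H'$, and the spaces $y(V_t\cap H)$ contribute $v'$. This proves the first two inequalities, which are trivial when $v'=0$.

For the last one, let $H''$ be the $F$-span of $V_T$, and let $k=\dim_FH''/H\geq1$. By Lemma \ref{L:product}(1), the spaces $(V_t\cap F)V_T$ contribute $\tau q(T)+kv$ to $H''/H$. This suffices if $k\geq2$ or $v'=0$. Otherwise $H''\neq\CC(C)=F(\theta)$, so some $y\in V_T$ has $\theta y\notin H''$. Then the spaces $y(V_t\cap H)$ contribute $v'$ to $\CC(C)/H''$. The claim is proved.

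We deduce from \eqref{E:four} that $\Delta(\tau)\geq-O(1)$. Indeed, if $\tau<t_2$, then $v=v'$ and we use $Q(\tau)\geq4v'$. If $\tau=t_2$, we use the first inequality of \eqref{E:Q} when $v\leq4v'$, and the second when $v\geq4v'$. So \eqref{E:claim} holds, and $v\geq g/14$. Taking $T=1$ in \eqref{E:four} and \eqref{E:Q}, we get
\[
2\sqrt{vv'}-v\leq o(g),\qquad2\sqrt{vv'}-4v'+\varepsilon g\leq o(g).
\]
The first inequality gives $4v'\leq v+o(g)$, which contradicts the second.

\textbf{Step 5} (Reduction of the cases $e=2,3$).
Let $t_0<t_1$ be the least $t$ for which $V_t$ generates $F$, and put $v_*=\int_0^{t_0}n$. Choose $y\in V_{t_0}$ outside the field generated by the $V_t$ with $t<t_0$. For $u<2t_0$, the space $R_{2,u}\cap F$ contains the direct sum of $V_{u/2}^2$ and $yV_{u-t_0}$. Therefore
\begin{equation}\label{E:five}
\int_0^{2t_0}\dim(R_{2,u}\cap F)\,du\geq5v_*-O(1).
\end{equation}
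Consider the modified filtration in which $V_t$ is replaced by $0$ for $t<t_0$. For it, $R_{2,u}$ vanishes when $u<2t_0$ and lies in $F$ when $u<t_0+t_1$. For the original filtration, the spaces $\theta V_{u-t_1}$ with $u<t_0+t_1$ contribute $v_*$ to $\CC(C)/F$. Thus, for $\tau\geq t_1$, the modification lowers $\int_0^{2\tau}f$ by at least $6v_*-O(1)$, while it lowers $6\int_0^\tau n$ by $6v_*$. So a lower bound for the modified $\Delta(\tau)$ holds for the original one, up to $O(1)$.

In Steps 6 and 7 we use the modified filtration to find $\tau\in[t_1,1]$ such that
\begin{equation}\label{E:goal}
\Delta(\tau)\geq\frac{2\varepsilon}3\int_{t_0}^\tau n(t)\,dt-O(1).
\end{equation}
This leads to a contradiction, as follows. By \eqref{E:claim}, we have $\tau=1-o(1)$, $\int_{t_0}^\tau n=o(g)$, and $\int_0^\tau n\geq g/7$. Since $n$ is non-decreasing, $t_0=1-o(1)$. By Lemma \ref{L:covers}, the image of $V_1$ in $\CC(C)/F$ has dimension at least $g/5$. So the spaces $V_tV_1$ with $t<t_0$ contribute at least $v_*+t_0g/5-O(1)$ to $\CC(C)/F$. With \eqref{E:five}, this gives $\Delta(1)\geq g/5-o(g)$, contrary to \eqref{E:claim}.

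For the modified filtration, choose an adapted basis of $V$ compatible with $X_0\subset V\cap H$ and ordered by weight. We arrange that it begins with a general basis of $V_{t_0}$, and that its first vector outside $F$ is $\theta$. Then $X_0(s)$ is birational on $Y$ as soon as its dimension is at least $3$. We run through this basis, and denote by $a,b,c$ the numbers of vectors encountered so far that belong to $X_0,X_1,X_2$. We stop according to a rule given below, and let $\tau$ be the weight of the last vector.

\textbf{Step 6} (Double covers).
Here $X_2=0$, $h>(\frac15+\varepsilon)g$, and $a\leq(\frac45-\varepsilon)g$. Stop as soon as $4b\geq a$. This happens within $V_1$, since $\dim V_1\geq(1-\varepsilon)g$. At that moment $b=a/4+O(1)$. Take the path $(x_0,x_1)=(4s,s)$ for $0\leq s\leq a/4$. Lemma \ref{L:product}(2) gives, up to $O(1)$,
\[
d_{00}\geq9s+\varepsilon x_0,\qquad d_{01}\geq6s .
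\]
By \eqref{E:volume} and \eqref{E:path}, again up to $O(1)$,
\[
\Delta(\tau)\geq\int(2d_{00}+d_{01}-6x_0)\,d\nu_0+\int(d_{01}-6x_1)\,d\nu_1\geq2\varepsilon\int x_0\,d\nu_0 .
\]
This implies \eqref{E:goal}, because $a+b\leq3a$ throughout the process.

\textbf{Step 7} (Triple covers).
Here $h>(\frac1{30}+\varepsilon)g$ and $a\leq\frac{19}{30}g$. We first check that $\dim X_2\geq\min(h,g/3-2)$. The pullbacks of the holomorphic differentials on $Y$ span an $F$-line $\Lambda$. If $\Lambda\not\subset H$, then $\dim X_2\geq h$. If $\Lambda\subset H$, then $V\cap H$ is the sum of these pullbacks and of a space of differentials of trace zero lying in one $F$-line. As in Lemma \ref{L:covers}, its dimension is then at most $h+\max(h,\frac{2g+1}3-h)\leq\frac23g+2$.

Put $\lambda=\min\bigl(\frac b{10},\frac{a-b}9\bigr)$, so that $\lambda\leq a/19\leq g/30$. Stop as soon as $b=a\geq1$ or $c\geq\max(1,\lambda)$. By the previous paragraph, this happens within $V_1$. At that moment $0\leq\lambda\leq c\leq\lambda+2$, and
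\[
(a,b,\lambda)=\lambda\,(19,10,1)+\mu\,\mathbf w,\qquad\mu\geq0,
\]
where $\mathbf w=(1,1,0)$ if $\lambda=(a-b)/9$, and $\mathbf w=(1,0,0)$ otherwise. Take the path equal to $s(19,10,1)$ for $s\leq\lambda$, and to $\lambda(19,10,1)+(s-\lambda)\mathbf w$ for $\lambda\leq s\leq\lambda+\mu$. Along it, $x_2\leq x_0/19$, $x_2\leq x_1/10$, and $\min(x_0,h)\geq x_0/19+\varepsilon x_0$. Up to $O(1)$, Lemma \ref{L:product}(2) gives
\[
d_{00}\geq2x_0+x_2+\varepsilon x_0,\qquad d_{01}\geq x_0+x_1+x_2,\qquad d_{02}\geq x_0+2x_2 .
\]
If $X_1(s)$ is birational on $Y$, it also gives $d_{11}\geq2x_1+x_2$. If not, Lemma \ref{L:product}(1) gives $d_{11}\geq2x_1$ and $d_{01}\geq x_0+2x_1\geq x_0+x_1+3x_2$. In both cases, for every non-decreasing $1$-Lipschitz function $\psi$,
\begin{equation}\label{E:either}
d_{01}+2\psi(d_{11})\geq x_0+x_1+x_2+2\psi(2x_1+x_2)-O(1).
\end{equation}

Define $\phi(y)=\frac27\min(y,21\lambda)$ and $\psi(y)=\frac57\min(y,21\lambda)$. Then add $\max(y-21\lambda,0)$ to $\psi$ if $\mathbf w=(1,1,0)$, and to $\phi$ if $\mathbf w=(1,0,0)$. The resulting functions satisfy $\phi(y)+\psi(y)=y$ and are non-decreasing. The image of $R_{2,u}$ in $\CC(C)/H$ therefore has dimension at least $\max(f_{02},f_{11})\geq\phi(f_{02})+\psi(f_{11})$. Write $\Phi=\phi(x_0+2x_2)$ and $\Psi=\psi(2x_1+x_2)$. From \eqref{E:volume}, \eqref{E:path}, and \eqref{E:either}, we obtain
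\begin{multline*}
\Delta(\tau)\geq2\varepsilon\int x_0\,d\nu_0+\int(-x_0+x_1+3x_2+\Phi)\,d\nu_0\\
+\int(x_0-5x_1+x_2+2\Psi)\,d\nu_1+\int(\Phi-6x_2)\,d\nu_2-O(1).
\end{multline*}
With $t=s-\lambda$, the last three integrands take the following values.
\[
\begin{array}{c|c|c|c}
(x_0,x_1,x_2)&\Phi&\Psi&\text{integrands}\\ \hline
(19s,\,10s,\,s)&6s&15s&0,\ 0,\ 0\\
(19\lambda+t,\,10\lambda+t,\,\lambda)&6\lambda&15\lambda+2t&0,\ 0,\ 0\\
(19\lambda+t,\,10\lambda,\,\lambda)&6\lambda+t&15\lambda&0,\ t,\ t
\end{array}
\]
They are non-negative. Since $a+b+c\leq3a$ throughout the process, \eqref{E:goal} follows. This completes the proof.
\end{proof}

\subsection{A construction of the first set}\label{S:first}
For the rest of the section, fix a normalized filtration of $V$, put $\sigma=w(V)$, and refine the filtration to a complete flag.

\begin{prop}\label{P:first}
There is a subspace $A_0\subset V$ of dimension $\tO(1)$ such that $A_0V=R_2$, and such that $R_2$ has weight at most $(6-\delta_0/2)\sigma$ as a quotient of $A_0\otimes V$.
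\end{prop}

\begin{proof}
Put $\eta=\delta_0/20$. Let $U_1\subset\dots\subset U_N=V$ be the non-zero members of the flag whose codimension is $0$ or of the form $\lfloor(1+\eta)^j\rfloor$. Then $N=O(\log g)$. Put $U_0=0$, and let $i(t)$ be the largest $i$ with $U_i\subset V_t$. Then $c(U_{i(t)})\leq(1+\eta)c(V_t)$.

Let $A^{(j)}$ be spanned by $k=\lceil\log^3g\rceil$ general elements of $U_j$. For $1\leq i\leq j$, Lemma \ref{L:few} gives a subspace $U_{ij}\subset U_i$, of codimension at most $30c(U_i)/(k-3)$ in $U_i$, with $U_jU_{ij}\subset A^{(j)}U_i$. Put $U'_0=0$ and $U'_i=\bigcap_{i\leq i'\leq j}U_{i'j}$. These spaces increase with $i$, and
\[
c(U'_i)\leq\Bigl(1+\frac{30N^2}{k-3}\Bigr)c(U_i)=(1+o(1))\,c(U_i).
\]
Choose $x\neq0$ in $V_0$. Then $V'_t=\CC x+U'_{i(t)}$, for $t\geq0$, defines a normalized filtration of $V$ of weight at most $(1+\eta+o(1))\sigma$. Let $A_0=\CC x+\sum_jA^{(j)}$. By construction,
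\[
V'_sV'_t\subset(A_0\cap V_s)V_t+(A_0\cap V_t)V_s .
\]
It remains to apply Proposition \ref{P:quadratic} to the filtration $V'_t$.
\end{proof}

\subsection{Cosyzygies of a few general sections}\label{S:petri}
Let $W\subset V$ have codimension $c$ with $1\leq c\leq g^{2/3}+1$. The next result plays the role of Petri's theorem.

\begin{prop}\label{P:petri}
A general subspace $A\subset W$ of dimension $m=\lceil\log^2g\rceil$ satisfies
\begin{gather*}
\dim B_0(A)\geq z_0(m)-\tO(c),\qquad\dim B_1(A)\geq z_1(m)-\tO(c),\\
\dim B_2(A)\geq z_2(m)-O(g).
\end{gather*}
\end{prop}

We use the notation of \S\ref{S:kernel}, and put $\zeta=1/24000$. For a non-empty subset $G\subset S$, let $W_G=W(-(S\setminus G))$. Let $A_G$ be spanned by $P$ and $1000$ general elements of $W_G$. Its base divisor is $D+(S\setminus G)$.

\begin{lemma}\label{L:twist}
If $|G|\leq\zeta g$, $E\subset S\setminus G$, and $|E|\leq\zeta|G|-c$, then $\df(A_G,E)\leq c$.
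\end{lemma}

\begin{proof}
The ordered set $S$ and the chosen elements of $W_G$ vary in an irreducible family, and the points of $S$ can be permuted. So for general choices, $\df(A_G,E)$ depends only on $|G|$ and $|E|$. Fix $|G|$, and denote this number by $\chi(|E|)$.

Choose an integer $N\in[g/6000,g/3000]$ such that $|G|$ divides $|S|-N$. Take $E\subset S$ with $|E|=N$, and partition $S\setminus E$ into sets $G_1,\dots,G_r$ of size $|G|$. Put $U=\HH^0(K-E)$. Since $W(-E)=\sum W_{G_i}$, the space $\sum A_{G_i}$ contains $1000$ general elements of $W(-E)$. By Lemma \ref{L:few}, its product with $U$ contains $W(-E)U'$ for some $U'$ of codimension at most $N/20$ in $U$. By Proposition \ref{P:noether}, this product has codimension at most $\frac43(c+2N+\frac N{20})\leq\frac{11}4N$ in $R_2$. Hence it has codimension at most $\frac34N$ in $\HH^0(2K-D-2E)$. In other words,
\[
\dim\frac{\sum_iA_{G_i}U}{PU}\geq r|G|+\df(P,E)-\tfrac34N .
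\]
On the other hand, $\dim A_{G_i}U/PU=|G|+\df(P,E)-\chi(N)$ for each $i$. Using Lemma \ref{L:defect}(2), we get $r(\df(P,E)-\chi(N))\geq N/4$. As $r\leq g/|G|$, this yields
\begin{equation}\label{E:chi}
\chi(N)\leq N+c-\zeta|G| .
\end{equation}

By Lemma \ref{L:defect}(1) and Serre duality, $\chi(|E|)=h^0(M_{A_G}^\vee(E))-\dim A_G$ for all $E\subset S\setminus G$. For distinct points $y,y'\notin E$, the spaces of sections of $M_{A_G}^\vee(E+y)$ and $M_{A_G}^\vee(E+y')$ intersect in that of $M_{A_G}^\vee(E)$. So $\chi$ is convex. It is also non-negative, non-decreasing, and integer-valued. If $\chi(j)>\chi(0)$ for some $j\leq N$, then $\chi(N)\geq N-j+1$, and \eqref{E:chi} gives $j>\zeta|G|-c$. Hence $\chi(j)=\chi(0)\leq c$ for $j\leq\zeta|G|-c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:petri}]
We first show that, for an absolute constant $C_0$, a general subspace $A\subset W$ of dimension $i$ with $3\leq i\leq m$ satisfies
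\begin{equation}\label{E:decay}
\kappa(A)=O\bigl(g\exp(-i/C_0)+i(i+c)\bigr).
\end{equation}
By semicontinuity, it suffices to find one such subspace with base divisor $D$.

Let $n_0$ be an integer with $(2c+2)/\zeta\leq n_0\leq|S|$. Choose subsets $G_0\subset\dots\subset G_r=S$ and $G'_j\subset G_j$ with
\[
|G_0|=n_0,\qquad|G'_j|=\min(|G_j|,\lfloor\zeta g\rfloor),\qquad|G_{j+1}\setminus G_j|=\lfloor\zeta|G'_j|\rfloor-c\geq\tfrac12\zeta|G'_j| ,
\]
except that the last difference may be smaller. Then $r=O(1+\log(g/n_0))$. Start with $P$, for which $\kappa(P)=0$. For $j=0,\dots,r$ in turn, adjoin a general element of $W_{G_j}$, and then the generators of $A_{G'_j}$ one at a time. The result has base divisor $D$ and dimension at most $C_0(1+\log(g/n_0))$. We may then adjoin further elements of $W$ to reach any larger dimension $i$.

Apply Lemma \ref{L:defect}(4) to each addition. The first one removes the base points $G_0$, and its defect term is at most $n_0+c$. The addition that removes $G_{j+1}\setminus G_j$ has defect term at most $c$, by Lemmas \ref{L:twist} and \ref{L:defect}(3). The others remove no base points, and their defect terms are at most $c$. So $\kappa(A)\leq n_0+i(i+c)$. For $i\geq2C_0$, we get \eqref{E:decay} by taking for $n_0$ the least admissible integer that is at least $g\exp(1-i/C_0)$. For $i<2C_0$, adjoining general elements of $W$ to $P$ already gives $\kappa(A)=O(g)$.

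Now let $A$ be general of dimension $m$. Then $h^1(M_A\otimes K)\leq m+c$ by Lemma \ref{L:defect} and semicontinuity, and $\kappa(A)=\tO(c)$ by \eqref{E:decay}. Let $A^3\subset\dots\subset A^m=A$ be a general flag. All its members have base divisor $D$, and $M_{A^3}$ has rank $2$. The third exterior power of \eqref{E:kernel} gives
\[
h^1(\Ext^3M_A\otimes K)\leq\sum_{i=3}^{m-1}\kappa(A^i)=O(g).
\]
Finally, the kernel of $d$ on $\Ext^{j+1}A\otimes V$ is $\HH^0(\Ext^{j+1}M_A\otimes K)$. By Riemann--Roch,
\[
\dim B_j(A)=z_j(m)+\binom m{j+1}-\binom{m-2}j\deg D-h^1(\Ext^{j+1}M_A\otimes K).
\]
Since $\deg D\leq2c$, the proposition follows.
\end{proof}

\subsection{A construction of the second and third sets}\label{S:second}

\begin{proof}[Proof of Proposition \ref{P:sets}]
Let $W_1\subset W_2$ be the members of the flag of codimensions $\lceil g^{2/3}\rceil$ and $\lceil g^{1/3}\rceil$. Their elements have weights at most $g^{-2/3}\sigma$ and $g^{-1/3}\sigma$, respectively. Let $A_1\subset W_1$ and $A'_2\subset W_2$ be general subspaces of dimension $\lceil\log^2g\rceil$. Put $A_2=A_1+A'_2$ and $A=A_2+A_0$, where $A_0$ is as in Proposition \ref{P:first}. Choose an adapted basis compatible with $A_1\subset A_2\subset A$. We take $\delta=\delta_0/2$, and let $\cC_0$ be a maximal independent set of order $0$ in $A$ of least weight.

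Choose maximal independent sets of orders $0,1,2$ in $A_1$. Let $\cC_2$ be their extension of order $2$ to $A$, as in Lemma \ref{L:extension}. It has at least $z_2(m)-O(g)$ elements, by Proposition \ref{P:petri} and \eqref{E:vandermonde}.

To obtain $\cC_1$, first extend the sets of orders $0$ and $1$ from $A_1$ to $A_2$. For $j=0,1$, this gives an independent set of order $j$ with at least $z_j(\dim A_2)-\tO(g^{2/3})$ elements. The same argument applied to $A'_2\subset A_2$, in a suitable basis, shows that $\dim B_j(A_2)\geq z_j(\dim A_2)-\tO(g^{1/3})$. We can therefore reach this size by adding $\tO(g^{2/3})$ \emph{extra} monomials in $A_2$. Let $\cC_1$ be the extension of order $1$ to $A$ of the two enlarged sets. It has at least $z_1(m)-\tO(g^{1/3})$ elements.

The factors of the members of $\cC_1$ and $\cC_2$ are of four kinds.
\begin{enumerate}
\item Last factors. Each basis vector occurs at most $m^3$ times, for a total weight $\tO(1)\sigma$.
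\item Wedge factors in $A_1$. There are $\tO(g)$ of them, each of weight at most $g^{-2/3}\sigma$.
\item Wedge factors of extra monomials. There are $\tO(g^{2/3})$ of them, each of weight at most $g^{-1/3}\sigma$.
\item Wedge factors introduced by Lemma \ref{L:extension}. An independent set in $A$ has at most $3g-3$ elements if its order is $0$. One of order $1$ in $A_1$ has at most $(3g-3)\dim A_1$ elements. So each basis vector of $A$ is introduced at most $3g-3$ times in $\cC_1$, and at most $(3g-3)m$ times in $\cC_2$.
\end{enumerate}
This gives the stated bounds on the weights. If $\cC_j$ has more than $z_j(m)$ elements, we discard the excess.
\end{proof}

\section{Unstable syzygy points}\label{S:examples}

We now prove Theorem \ref{T:sharp}. Let $\pi\colon C\to Y$ be a simple cyclic cover of degree $e$ defined by $L$, and let $h$ be the genus of $Y$. Every ramified double cover has this form. With $N=K_Y+(e-1)L$, we have $K=\pi^*N$ and
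\begin{equation}\label{E:eigen}
R_m=\bigoplus_{i=0}^{e-1}\HH^0(Y,mN-iL).
\end{equation}
We use the Castelnuovo--Severi inequality: if $C$ has maps of degrees $e_1,e_2$ to curves of genera $h_1,h_2$ which do not factor through a common map of degree greater than $1$, then $g\leq e_1h_1+e_2h_2+(e_1-1)(e_2-1)$.

\subsection{Double and triple covers}
Let $C$ be as in part (1). If $h\geq1$, then $C$ is not trigonal by the Castelnuovo--Severi inequality, so it satisfies $(N_1)$ by Petri's theorem.

Give weight $i$ to the $i^{th}$ summand in \eqref{E:eigen}. This makes $R=\bigoplus R_m$ a filtered ring. Its associated graded ring is a module over $\Sym\HH^0(N)$, and is the direct sum of the modules $\bigoplus_m\HH^0(mN-iL)$. The bundle $N$ is globally generated. Let $M$ be the kernel of $\HH^0(N)\otimes\cO_Y\to N$; its rank $r$ is greater than $p$. For $j<p$ and $q\geq3$, the Koszul group $K_{j,q}$ of the $i^{th}$ module embeds in $\HH^1(\Ext^{j+1}M\otimes((q-1)N-iL))$, which is dual to
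\[
\HH^0\bigl(\Ext^{r-j-1}M\otimes(-(q-3)N-(e-1-i)L)\bigr)=0 .
\]
Adjoining the remaining variables one at a time, we see that the same Koszul groups vanish over $\Sym V$. Thus the complex
\[
\Ext^pV\otimes R_2\to\Ext^{p-1}V\otimes R_3\to\dots\to R_{p+2}\to0
\]
and its associated graded complex are both exact after the first term. The weight of the first kernel, filtered as a subspace, is therefore the alternating sum of the weights of the terms. By $(N_p)$ this kernel is $B_p(V)$, and its weight as a quotient of $\Gamma_p$ is at least as large.

Put $\sigma=w(V)$. By Riemann--Roch, the filtration \eqref{E:eigen} of $R_m$ has weight
\[
w_m=(m-1)(e-1)(g-1)+\sigma-(e-1)\qquad(m\geq2).
\]
So the left side of \eqref{E:HM} exceeds the right side by at least
\begin{multline*}
\sum_{i=0}^p(-1)^i\binom g{p-i}\Bigl(w_{i+2}-(i+2)(2i+3)(g-1)\frac\sigma g\Bigr)\\
=\binom{g-1}p(g-p-2)\Bigl(e-1-\frac{5g-4p-6}{g-2}\cdot\frac\sigma g\Bigr).
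\end{multline*}
Here we used $\sum_i(-1)^i\binom g{p-i}\binom{i+k}k=\binom{g-k-1}p$ for $k=0,1,2$. For $p\geq1$, the result is positive if $5\sigma<(e-1)g$. We have $\sigma=h$ for $e=2$, and $\sigma=\frac{g-1}3+2h$ for $e=3$. This proves part (1).

\subsection{Quadruple covers of elliptic curves}
Let $e=4$, $h=1$, and $l=\deg L$, so that $g=6l+1$. The only intermediate curve of $\pi$ has genus $2l+1$. By the Castelnuovo--Severi inequality, the target of any other map of degree $2$ or $3$ from $C$ has genus at least $(g-10)/3$. So $C$ satisfies \eqref{E:star}.

Let $\operatorname{tr}\colon V\to\HH^0(K_Y)=\CC$ be the trace. Its kernel is $W=\HH^0(3L)\oplus\HH^0(2L)\oplus\HH^0(L)$. Take the filtration with weight $0$ on $W$ and weight $1$ on $V/W$, so that $w(V)=1$. Let $p=\lceil7\sqrt g\,\rceil$, and define $\beta,\rho,\rho'$ as in Section \ref{S:stability}. The part of $B_p(V)$ of weight $0$ is $B'=d(\Ext^{p+1}W\otimes W)$. By Lemma \ref{L:extension} for $W\subset V$,
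\[
w(B_p(V))\geq\dim B_p(V)/B'\geq\dim B_{p-1}(W)+\dim B_p(W)/B' .
\]
Proposition \ref{P:petri} with $c=1$, together with Lemma \ref{L:extension} and \eqref{E:vandermonde}, gives $\dim B_{p-1}(W)\geq\rho'-o(\beta)$.

For a general point $y\in Y$, let $f_1,\dots,f_4\in V^\vee$ be the evaluations at the points of $\pi^{-1}(y)$, normalized so that $\sum f_i=\operatorname{tr}$. Their sum vanishes on $W$. Hence $\omega_y=f_1\wedge f_2\wedge f_3\in\Ext^3W^\vee$ is divisible by each of the four $f_i$. Let $\omega\in\Ext^{p+1}W^\vee$ be a multiple of $\omega_y$, and write $\omega=f_i\wedge\omega_i$. The functional $\omega\otimes f_i$ on $\Ext^{p+1}W\otimes V$ equals $(\omega_i\otimes f_i^2)\circ d$. So $\omega\otimes\operatorname{tr}$ factors through $B_p(W)$, and it vanishes on $B'$. It follows that $\dim B_p(W)/B'$ is at least the dimension in degree $p+1$ of the ideal of $\Ext W^\vee$ generated by the $\omega_y$.

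The fibers over $l-1$ general points impose $3(l-1)$ independent conditions on $W$. In a suitable basis of $W^\vee$, the corresponding forms $\omega_y$ are thus products of $l-1$ disjoint triples of basis vectors. Counting their multiples, we find
\[
\dim B_p(W)/B'\geq(l-1)\binom{g-4}{p-2}-l^2\binom{g-7}{p-5}=\Bigl(\frac{49}6+o(1)\Bigr)\beta .
\]
Therefore $w(B_p(V))\geq\rho'+8\beta$ for large $g$. By \eqref{E:upper} and \eqref{E:target}, the right side of \eqref{E:HM} is at most $\rho'+(6+o(1))\beta$. This proves part (2). \qed

\end{document}
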